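\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathbf H}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title[Finite abelian subgroups of Cremona groups]{Finite abelian subgroups of Cremona groups of arbitrary rank over the field of rational numbers}
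\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite abelian subgroup of the Cremona group of rank $n\geqslant 2$ over $\QQ$ has order at most $(C\log n)^n$, where $C$ is an effective absolute constant. There are such subgroups of order $6^n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The model for all bounds on finite groups defined over $\QQ$ is the following classical result.

\begin{theorem}[Minkowski \cite{Mi}]
The order of a finite subgroup of $\GL_n(\QQ)$ divides $\prod_p p^{M(n,p)}$, where $M(n,p)=\sum_{i\geqslant0}\lfloor n/(p^i(p-1))\rfloor$.
\end{theorem}

Serre \cite{Se} found its analogue for the plane Cremona group, and asked what happens for the groups $\Cr_n(k)=\Bir(\PP^n_k)$ of higher rank. Boundedness was established by Prokhorov and Shramov. Their proof relies on the boundedness of terminal Fano varieties and yields no rate of growth in $n$.

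\begin{theorem}[{\cite[Theorem 1.4]{PS}, \cite{Bi}}]
If $X$ is a variety over a finitely generated field of characteristic $0$, then the orders of finite subgroups of $\Bir(X)$ are bounded.
\end{theorem}

In ranks $2$ and $3$ there are explicit bounds, due to Abouelsaad and to Zaitsev. They use classification results for del Pezzo surfaces and Fano threefolds.

\begin{theorem}[\cite{Ab}, \cite{Za}]
The largest order of a finite subgroup of $\Cr_2(\QQ)$ is $432$. Finite subgroups of $\Cr_3(\QQ)$ have order less than $10^{17}$.
\end{theorem}

In arbitrary rank, the explicit results in the literature treat one prime at a time. Koll\'ar and Zhuang \cite{KZ} bound the rank of an abelian $p$-subgroup by $pn/(p-1)$. Haution \cite{Ha} shows that $\Cr_n(\QQ)$ has no element of order $p^s$ for $s>1+\lfloor n/(p-1)\rfloor+\lfloor\log_pn\rfloor$. Neither result limits the primes that occur, so they do not bound even the orders of cyclic subgroups. We prove a bound for abelian subgroups that holds in every rank and is close to optimal.

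\begin{theorem}\label{theo: main}
There is an effective absolute constant $C$ with the following property. Let $k$ be a field of characteristic $0$ whose intersection with the maximal abelian extension of $\QQ$ lies in $\QQ(\xi_M)$. Let $X$ be a geometrically rationally connected variety of dimension $n\geqslant1$ over $k$, and let $G\subset\Bir(X)$ be a finite abelian subgroup. Then
$$|G|\leqslant\bigl(CM^4\log 2n\bigr)^n.$$
In particular, finite abelian subgroups of $\Cr_n(\QQ)$ have order at most $(C\log 2n)^n$.
\end{theorem}

Every finitely generated field of characteristic $0$ satisfies the assumption for some $M$, and $X$ need not have a $k$-point. The group $(\ZZ/6)^n$ acts faithfully on $(\PP^1_\QQ)^n$. Thus the largest order $\alpha(n)$ of a finite abelian subgroup of $\Cr_n(\QQ)$ satisfies
$$6\leqslant \alpha(n)^{1/n}\leqslant C\log 2n.$$
We do not know whether the logarithm can be removed. Arbitrary finite subgroups can be much larger: the wreath product $D_{12}\wr\mathfrak S_n$ of order $12^nn!$ also acts on $(\PP^1_\QQ)^n$. Theorem~\ref{theo: main} has the following consequences for non-abelian groups.

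\begin{cor}\label{cor: main}
Let $k$ and $X$ be as in Theorem~\ref{theo: main}, and let $G\subset\Bir(X)$ be any finite subgroup.
\begin{enumerate}
\item If $G$ is solvable of derived length $l$, then $|G|\leqslant(CM^4\log 2n)^{ln}$.
\item If $n\geqslant3$, then $|G|\leqslant n^{C'n\log\log n}$, where $C'$ depends only on $M$.
\end{enumerate}
\end{cor}

The second bound exceeds the order of the wreath product by a factor of order $\log\log n$ in the exponent. We do not determine the exact growth for arbitrary finite subgroups.

The proof of Theorem~\ref{theo: main} uses neither classification nor boundedness of Fano varieties. We study the characters of $G$ that occur in $H^0(X,-mK_X)$ for a Fano variety $X$. After passing to the fibres of a canonical fibration, there are few such characters. They are stable under the Galois group, and this forces them to lie close to a subgroup of the character group. The annihilator of this subgroup acts almost by scalars in low degrees, and geometry then shows that it is small.

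Several ideas come from earlier work. Cutting down log canonical centres goes back to \cite{AS}, and fibrations by subvarieties of small degree appear in \cite{HK}. The functional of Section~\ref{sect: centres} is a finite-level version of the $H$-functional studied in \cite{HL,BLXZ}; we believe that a similar one is used in \cite{OA}. Our uniqueness argument follows \cite{AZ,XZ,Zhu}. The cost defined in Section~\ref{sect: Frobenius} is related to Frobenius--Seshadri constants \cite{MS} and to centres of $F$-purity \cite{Sc}. The combinatorial step adapts the entropy method of Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2}.

The paper is organized as follows. Section~\ref{sect: Frobenius} gives two-sided bounds for Hilbert functions of fibres. In Section~\ref{sect: centres} we construct fibrations by log canonical centres. In Section~\ref{sect: small} we iterate this construction and control the growth of the number of characters. Theorem~\ref{theo: main} and Corollary~\ref{cor: main} are proved in Section~\ref{sect: abelian}. Appendix~\ref{sect: appendix} contains the combinatorial part.

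Throughout, $\xi_M$ is a primitive root of unity of order $M$, a bar denotes algebraic closure, and $\log$ is the natural logarithm. For a field $E$ and a set $V$, we write $E\cdot V$ for the $E$-span of $V$. A Fano variety is a normal projective variety with ample $\QQ$-Cartier anticanonical class. The log discrepancy of a valuation $v$ is denoted by $A(v)$; see \cite{JM} for this notion and for quasi-monomial valuations.

\section{Hilbert functions and the Frobenius map}\label{sect: Frobenius}

In this section we find a range of degrees in which the Hilbert function of a fibre is governed by its leading coefficient.

In Sections~\ref{sect: Frobenius}--\ref{sect: small}, $X$ is a Fano variety of dimension $n\geqslant1$ over an algebraically closed field $\kappa$ of characteristic $0$. Put $K=\kappa(X)$ and
$$R=\bigoplus_{m\geqslant0}R_m,\qquad R_m=H^0(X,-mK_X)\subset K_m,$$
where $K_m$ is the one-dimensional $K$-space of rational sections. All automorphisms of $X$, including the semilinear ones, act on $R$.

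By a \emph{subfield} we mean a field $E$ with $\kappa\subset E\subset K$. Put
$$d(E)=\operatorname{trdeg}_EK,\qquad N_E(m)=\dim_E(E\cdot R_m),\qquad \vol(E)=\lim_{m\to\infty}\frac{N_E(m)}{m^{d(E)}}.$$
The limit exists and is positive, because $E\cdot R$ is a finitely generated graded domain of dimension $d(E)+1$ over $E$ that is nonzero in all large degrees. If $E$ is the function field of the base of a rational fibration, then $N_E$ is the Hilbert function of $R$ restricted to the generic fibre.

Given finitely many subfields and elements, we can spread them out together with $X$ and $R$ over a finitely generated subring of $\kappa$. A statement holds \emph{for a general reduction} if it holds for the geometric fibres over all closed points of a dense open subset of the spectrum of this subring. We keep the same notation for reduced objects. For a general reduction, $X$ is normal, $R$ is its anticanonical ring, and the extensions between the chosen subfields are separable of unchanged transcendence degree. By generic flatness for the finitely generated algebras $E\cdot R$, the functions $N_E$ are unchanged as well. The letter $q$ always denotes a power of the characteristic.

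\begin{definition}
A subfield $E$ has \emph{cost at most $\sigma$} if, for a general reduction and all sufficiently large $q$, there are an integer $0\leqslant l\leqslant\sigma q$ and a nonzero $u\in K_l$ such that
$$uE\subset E^q\cdot R_l.$$
\end{definition}

The field $\kappa$ has cost $0$. The field $K$ has finite cost. Indeed, take a transcendence basis $z_i=g_i/g_0$ with $g_0,\dots,g_n\in R_m$. The monomials in the $z_i$ with exponents less than $q$ span $K$ over $K^q$, so the cost is at most $mn$.

\begin{propos}\label{prop: Hilbert}
Suppose that $K$ has cost at most $\tau$. Let $E$ be a subfield and $d=d(E)$.
\begin{enumerate}
\item For all $m\geqslant0$ we have $N_E(m)\leqslant\vol(E)(m+\tau)^d$.
\item If $E$ has cost at most $\sigma$ and $m+1>\tau+\sigma$, then
$$N_E(m)\geqslant\vol(E)(m+1-\tau-\sigma)^d.$$
\end{enumerate}
\end{propos}

\begin{proof}
Pass to a general reduction. For large $q$ there is $l\leqslant\tau q$ with $K^q\cdot R_l=K_l$.

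We have $[K:EK^q]=q^d$, so $R_l$ contains $q^d$ elements $h_j$ that are linearly independent over $EK^q$. Let $g_i\in R_m$ be linearly independent over $E$. Since $K/E$ is separable, $K^q$ and $E$ are linearly disjoint over $E^q$. Hence the $g_i^q$ are linearly independent over $E$, and so are the products $g_i^qh_j$. Thus $q^dN_E(m)\leqslant N_E(qm+l)$. Letting $q\to\infty$ gives (1).

The Cartier trace on the smooth locus of $X$, twisted by $-(m+1)K_X$, is a nonzero additive map
$$T\colon K_{q(m+1)-1}\longrightarrow K_m.$$
It satisfies $T(f^qg)=fT(g)$ for $f\in K$, and it maps $R_{q(m+1)-1}$ into $R_m$. Choose $l'\leqslant\sigma q$ and $u\neq0$ with $uE\subset E^q\cdot R_{l'}$. Choose a basis $h_1,\dots,h_{q^n}\in R_l$ of $K_l$ over $K^q$, and put $a=q(m+1)-1-l-l'$. For $g\in E\cdot R_a$ we have $ugh_j\in E^q\cdot R_{q(m+1)-1}$. So we obtain a map
$$E\cdot R_a\longrightarrow(E\cdot R_m)^{\oplus q^n},\qquad g\longmapsto\bigl(T(ugh_j)\bigr)_j,$$
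which is semilinear with respect to the isomorphism $E^q\to E$. It is injective, because for $g\neq0$ the elements $ugh_j$ span the source of $T$ over $K^q$. As $[E:E^q]=q^{n-d}$, we get $q^{n-d}N_E(a)\leqslant q^nN_E(m)$. Letting $q\to\infty$ gives (2).
\end{proof}

\begin{cor}\label{cor: volume}
Suppose that $K$ has cost at most $\tau$. Then $\vol(E)\tau^{d(E)}\geqslant1$ for every subfield $E$. Moreover, $R_m\neq0$ for $m\geqslant\tau$, and $\tau\geqslant\frac12$.
\end{cor}

\begin{proof}
The first assertion is (1) for $m=0$, and the second follows from (2) for $E=\kappa$. If $\tau<1$, then $\vol(\kappa)(1-\tau)^n\leqslant N_\kappa(0)\leqslant\vol(\kappa)\tau^n$, which gives the third.
\end{proof}

\section{Fibrations by log canonical centres}\label{sect: centres}

The aim of this section is the following proposition. It enlarges a subfield at a controlled cost, so that few sections survive on the new fibre. For a finite abelian group $H\subset\Aut(X)$ and a character $\chi$ of $H$, let $R_{m,\chi}\subset R_m$ be the corresponding eigenspace.

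\begin{propos}\label{prop: step}
Let $H\subset\Aut(X)$ be a finite abelian group. Let $E\subset K^H$ be a subfield of cost at most $\sigma$ that is algebraically closed in $K^H$. Let $t>0$ be a rational number and $\ell\geqslant t$ an integer. Then there is a field $E\subset E'\subset K^H$, algebraically closed in $K^H$, such that:
\begin{enumerate}
\item $E'$ has cost at most $\sigma+2t$;
\item for every character $\chi$ of $H$,
$$\dim_{E'}(E'\cdot R_{\ell,\chi})\leqslant128^{d(E)}(18\ell/t)^{d(E')};$$
\item if $H$ is trivial, then every semilinear automorphism of $X$ that preserves $E$ also preserves $E'$.
\end{enumerate}
\end{propos}

We need two known results.

\begin{theorem}[{\cite[Theorem 3.11]{XZ}}]\label{theo: XZ}
Let $x$ be a smooth closed point of a variety over an algebraically closed field of characteristic $0$. Let $\mathfrak a_\bullet$ and $\mathfrak b_\bullet$ be graded sequences of $\mathfrak m_x$-primary ideals, and put $\mathfrak c_j=\sum_{i=0}^j\mathfrak a_i\cap\mathfrak b_{j-i}$. Then $\lct(\mathfrak c_\bullet)\leqslant\lct(\mathfrak a_\bullet)+\lct(\mathfrak b_\bullet)$.
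\end{theorem}

Let $\Val_x$ be the set of quasi-monomial valuations, including the trivial one, whose centre \emph{contains} $x$.

\begin{cor}\label{cor: sum}
For $v_1,v_2\in\Val_x$ and $\varepsilon>0$ there is $v\in\Val_x$ such that $v\geqslant v_1+v_2$ on $\OO_x$ and $A(v)\leqslant A(v_1)+A(v_2)+\varepsilon$.
\end{cor}

\begin{proof}
Each $v_i$ is monomial along a stratum of a log smooth model. Choose a point of this stratum over $x$ and give small positive weights to the remaining coordinates. This does not decrease $v_i$ on $\OO_x$ and changes $A(v_i)$ arbitrarily little. So we may assume that both centres equal $x$. Apply Theorem~\ref{theo: XZ} to the sequences of valuation ideals of $v_1$ and $v_2$, whose thresholds are at most $A(v_1)$ and $A(v_2)$. By the valuative formula for the threshold \cite{JM}, there is $v\in\Val_x$ with $v(\mathfrak c_\bullet)=1$ and the required log discrepancy. For nonzero $f\in\OO_x$ we have $f^j\in\mathfrak c_{\lfloor jv_1(f)\rfloor+\lfloor jv_2(f)\rfloor}$ for all $j$. Hence $v(f)\geqslant v_1(f)+v_2(f)$.
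\end{proof}

The second result is the comparison of multiplier ideals with test ideals, combined with the description of test ideals in regular rings.

\begin{theorem}[{\cite[Theorem 6.8]{HY}, \cite[\S2]{BMS}}]\label{theo: HY}
Let $(\OO,I)$ be the local ring of a smooth variety over $\kappa$ at a point that need not be closed. Let $\mathfrak a\subset\OO$ be a nonzero ideal and $c>0$ a rational number. For a general reduction and all sufficiently large $q$, one has $\mathfrak a^{\lceil cq\rceil}\not\subset I^{[q]}$ if and only if the original pair $(\OO,\mathfrak a^c)$ is klt.
\end{theorem}

We now fix the setting for Proposition~\ref{prop: step}. Put $d=d(E)$. If $d=0$, then $E=K^H$ and the choice $E'=E$ works. So let $d\geqslant1$.

Choose $r$ such that $\bigoplus_jR^H_{jr}$ is generated by $R^H_r$, and put
$$S=\bigoplus_{r\mid m}S_m,\qquad S_m=E\cdot R^H_m,\qquad Y=\operatorname{Proj}S.$$
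Then $Y$ is a geometrically integral variety of dimension $d$ over $E$ with function field $K^H$. Put $\lambda=\lceil\ell/t\rceil$. Choose a large integer $b$ such that $b'=b/\lambda$ is an integer divisible by $r|H|$, and $m=bt$ is an integer divisible by $(2d+2)r$. If $b$ is large enough, then
\begin{equation}\label{eq: generation}
S_{2m}=\sum_ig_iS_m\quad\text{for at most $8^{d+1}$ elements $g_i\in S_m$}.
\end{equation}
Indeed, $S$ is finite over a polynomial ring $E[x_0,\dots,x_d]$ with $x_i\in S_r$. Put $h=m/((2d+2)r)$. For large $m$, the space $S_{2m}$ is spanned by module generators multiplied by monomials of degree at least $(3d+3)h$ in the $x_i$. Each such monomial is divisible by one of the $\binom{3d+2}{d}$ monomials of degree $2d+2$ in the $x_i^h$.

Let $\Omega$ be an algebraically closed extension of $K^H$ of infinite transcendence degree. Call a point of $Y(\Omega)$ \emph{generic} if it is given by an $E$-embedding $K^H\to\Omega$. The group $\Aut(\Omega/E)$ acts transitively on generic points. Let $x$ be the one given by the inclusion. It is a smooth point of $Y_\Omega$, and no nonzero homogeneous element of $S$ vanishes at $x$.

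Put $V_j=S_j\otimes_E\Omega$. For $v\in\Val_x$ define
$$Z_j(v)=\min_{(s_i)}\sum_i\exp(-v(s_i)),\qquad \Phi(v)=bA(v)+\log Z_m(v),$$
where $(s_i)$ runs over the bases of $V_j$. The minimum is attained on every basis compatible with the filtration of $V_j$ by $v$.

\begin{lemma}\label{lemma: minimizer}
The function $\Phi$ attains its minimum on $\Val_x$, and all minimizers induce the same filtration of $V_m$. Let $v$ be a minimizer and $(s_i)$ any basis compatible with this filtration. Put
$$p_i=\frac{\exp(-v(s_i))}{Z_m(v)},\qquad\Delta=\frac1b\sum_ip_i\Div(s_i).$$
Then $(Y_\Omega,\Delta)$ is log canonical at $x$, and $v(\Delta)=A(v)$.
\end{lemma}

\begin{proof}
Fix a basis $(s_i)$ of $V_m$ and a log resolution of $\sum\Div(s_i)$ over the smooth locus of $Y_\Omega$. Retraction to the monomial valuations on this resolution preserves the numbers $v(s_i)$, does not increase $A(v)$, and does not shrink the centre. So it suffices to minimize
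$$bA(v)+\log\sum\exp(-v(s_i))$$
on the cones attached to the strata whose images contain $x$. On such a cone, $A(v)$ and $v(s_i)$ are linear forms with nonnegative integer coefficients. The logarithm is nonnegative, since some $s_i$ does not vanish at $x$. Therefore the minimum on the cone is attained. Bases are parametrized by a variety, so by Noetherian induction the resolutions can be chosen in finitely many families. Then only finitely many collections of linear forms occur. Hence $\Phi$ attains its minimum $\Phi_0$.

By Corollary~\ref{cor: sum}, for every basis and all $v_1,v_2\in\Val_x$ we have
\begin{equation}\label{eq: convexity}
bA(v_1)+bA(v_2)+\log\sum_i\exp\bigl(-v_1(s_i)-v_2(s_i)\bigr)\geqslant\Phi_0.
\end{equation}
Let $v$ and $v'$ be minimizers, and choose a basis compatible with both filtrations. Apply \eqref{eq: convexity} to $v/2$ and $v'/2$. By the Cauchy--Schwarz inequality the left side is at most $\Phi_0$. Equality forces $v(s_i)-v'(s_i)$ to be independent of $i$. This difference is zero, since some $s_i$ does not vanish at $x$. So the two filtrations agree.

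Finally, apply \eqref{eq: convexity} to $v$ and $\varepsilon u$, where $u\in\Val_x$, and differentiate at $\varepsilon=0$. We get $A(u)\geqslant u(\Delta)$. Differentiating $\Phi(cv)$ at $c=1$ gives $A(v)=v(\Delta)$.
\end{proof}

By uniqueness, the filtration is invariant under $\Aut(\Omega/K^H)$. Hence its field of definition $E_1\supset E$ lies in $K^H$. We define $E'$ to be the algebraic closure of $E_1$ in $K^H$, and put $d'=d(E')$.

If $H$ is trivial, a semilinear automorphism of $X$ preserving $E$ acts on $S$ and extends to $\Omega$. It then acts on $(Y_\Omega,V_m)$, fixes $x$ and preserves $\Phi$. So it preserves the filtration and the field $E'$. This proves assertion (3) of Proposition~\ref{prop: step}.

Let $F\subset Y_\Omega$ be the smallest closed subset that is defined over $E'$ and contains $x$. Its function field over $E'$ is $K^H$, so $F$ is irreducible of dimension $d'$. The point $x$ lies in no proper closed subset of $F$ defined over $\overline{E'}$.

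Choose a compatible basis $(s_i)$ in $S_m\otimes_EE'$, and a log resolution of $\sum\Div(s_i)$ defined over $\overline{E'}$. Fix a minimizer $v$. By Lemma~\ref{lemma: minimizer} it is a log canonical place of $\Delta$. Therefore it is monomial, with positive weights, along a stratum $\Sigma$ of the resolution. If $v$ is trivial, we take $\Sigma$ to be the whole resolution.

\begin{lemma}\label{lemma: centre}
The centre of $v$ is $F$.
\end{lemma}

\begin{proof}
The centre $W$ is the closure of the image of $\Sigma$. It is defined over $\overline{E'}$ and contains $x$, so $W\supset F$. Since $W$ contains a generic point of $Y$, such points are dense in $W$. Let $y=\gamma(x)$ be one of them, with $\gamma\in\Aut(\Omega/E)$. Then $\gamma^{-1}(v)$ lies in $\Val_x$ and is again a minimizer. Hence $\gamma$ preserves the filtration, that is, it fixes $E_1$ pointwise. As $E'/E_1$ is finite, there are only finitely many possibilities for the subvariety $\gamma(F)$, which contains $y$. Thus $\dim W\leqslant d'$, and $W=F$.
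\end{proof}

\begin{lemma}\label{lemma: cost}
The field $E'$ has cost at most $\sigma+2t$.
\end{lemma}

\begin{proof}
We may assume that $E'\neq E$. Let $(\OO,I)$ be the localization of $K^H\otimes_EE'$ at the kernel of the multiplication map to $K^H$. This is the local ring of $Y_{E'}$ along $F$. Write a transcendence basis of $E'/E$ as $z_i=g_i/g_0$, with all $g_i$ in some $S_{m_1}$. We trivialize sections using a nonzero element of $S_r$. Then the sections
$$y_i=g_i\otimes1-g_0\otimes z_i\in S_{m_1}\otimes_EE'$$
generate $I$.

Fix a rational $\delta>0$ with $\delta m_1<t$. The pair $(\OO,\Delta)$ is log canonical, and $v(I)>0$ by Lemma~\ref{lemma: centre}. Decrease all the coefficients $p_i/b$ slightly to rational numbers. Since $m/b=t$, we obtain a divisor $\frac1a\Div(f)$ with $f\in S_{m_2}\otimes_EE'$ and $m_2<at$. We may assume that $c=a\delta$ is an integer. The pair $(\OO,f^{1/a})$ is klt. If the decrease is small enough, the valuation $v$ shows that $(\OO,(fI^c)^{1/a})$ is not klt.

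Pass to a general reduction, let $q$ be large, and put $N=\lceil q/a\rceil$. By Theorem~\ref{theo: HY},
$$f^N\notin I^{[q]},\qquad f^NI^{cN}\subset I^{[q]}.$$
Multiplying $f^N$ by a suitable monomial of degree less than $cN$ in the $y_i$, we get a section $g\in S_l\otimes_EE'$ with $g\notin I^{[q]}$ and $Ig\subset I^{[q]}$. Here $l\leqslant N(m_2+cm_1)\leqslant2tq$.

Put $L=EE'^q$. Then $\OO/I^{[q]}=K^H\otimes_LE'$. Choose a basis $(e_i)$ of $E'$ over $L$, and write the class of $g$ as $\sum a_i\otimes e_i$. The elements $a_i$ lie in $L\cdot R_l$, and they are not all zero. Since $I$ annihilates this class, for every $e\in E'$ we have
$$\sum ea_i\otimes e_i=\sum a_i\otimes ee_i.$$
So the $L$-span of the $a_i$ is stable under multiplication by $E'$. It follows that $u'E'\subset EE'^q\cdot R_l$ for some $u'\neq0$. By assumption, $uE\subset E^q\cdot R_{l'}$ for some $u\neq0$ and $l'\leqslant\sigma q$. Therefore $uu'E'\subset E'^q\cdot R_{l+l'}$.
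\end{proof}

\begin{lemma}\label{lemma: count}
For every character $\chi$ we have $\dim_{E'}(E'\cdot R_{\ell,\chi})\leqslant2\cdot8^{d+1}(9\lambda)^{d'}$.
\end{lemma}

\begin{proof}
We first refine $v$. By generic smoothness, $F$ is smooth at $x$ and $\Sigma\to F$ is smooth over $x$. Choose a point of $\Sigma$ over $x$ that lies on no exceptional divisor other than those containing $\Sigma$. At this point choose local coordinates that include equations of the divisors defining $\Sigma$, and functions $z_1,\dots,z_{d'}\in\OO_x$ restricting to local coordinates on $F$.

For nonzero $f\in\OO_x$, consider the terms of least $v$-weight in its power series. Let $w(f)\in\ZZ_{\geqslant0}^{d'}$ be the least exponent of $z$ among these terms in the graded lexicographic order. Then $\nu=(v,w)$ is a valuation, where values are compared first by $v$. If $f|_F\neq0$, then $v(f)=0$ and $w(f)$ is the least exponent of $f|_F$. Call a family of sections \emph{adapted} if the value of $\nu$ on every nontrivial linear combination is the least of its values on the sections involved.

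Choose an adapted basis $(s_i)$ of $V_m$. It is compatible with $v$, so Lemma~\ref{lemma: minimizer} applies to it. Let $v_\varepsilon$ be obtained from $v$ by giving each $z_i$ a small weight $\varepsilon$. Then
$$A(v_\varepsilon)=A(v)+\varepsilon d',\qquad v_\varepsilon(s_i)=v(s_i)+\varepsilon|w(s_i)|,$$
where $|w|$ is the sum of the coordinates. Lemma~\ref{lemma: minimizer} gives $\sum p_i|w(s_i)|\leqslant bd'$. So the indices with $|w(s_i)|\leqslant2bd'$ carry at least half of the total weight $\sum p_i=1$. For these indices, the vector $\lfloor w(s_i)/b'\rfloor$ takes at most $\binom{(2\lambda+1)d'}{d'}\leqslant(9\lambda)^{d'}$ values. Hence there is a set $J$ of indices on which this vector is constant and
\begin{equation}\label{eq: box}
\sum_{i\in J}\exp(-v(s_i))\geqslant\frac{Z_m(v)}{2(9\lambda)^{d'}}.
\end{equation}

Let $N$ be the dimension in the statement, and suppose that $N>0$. Fix a nonzero $h\in R_{\ell,\chi}$. The functions in $h^{-1}R_{\ell,\chi}\subset K^H$ are regular at $x$, and their restrictions to $F$ span a space of dimension $N$ over $\Omega$. Choose $\Omega$-linear combinations $\varphi_1,\dots,\varphi_N$ of these functions whose restrictions are nonzero and have distinct least exponents. Since $r|H|$ divides $b'$, we have $h^{b'}\varphi_j^{b'}\in V_{b'\ell}$. Moreover, $b'\ell\leqslant m$. Multiplying by a nonzero element of $S_{m-b'\ell}$, we get sections $f_j\in V_m$ with
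$$\nu(f_j)=(0,b'w(\varphi_j)).$$

Consider the products $s_if_j$ with $i\in J$. The vectors $\lfloor w(s_if_j)/b'\rfloor$ are different for different $j$, so these products form an adapted family in $V_{2m}$. Together with \eqref{eq: box}, this gives
$$Z_{2m}(v)\geqslant\frac{N\,Z_m(v)}{2(9\lambda)^{d'}}.$$
On the other hand, by \eqref{eq: generation} a basis of $V_{2m}$ can be chosen among the products $g_js_i$. Hence $Z_{2m}(v)\leqslant8^{d+1}Z_m(v)$, and the lemma follows.
\end{proof}

Since $2\cdot8^{d+1}\leqslant128^d$ and $\lambda\leqslant2\ell/t$, Lemmas~\ref{lemma: cost} and~\ref{lemma: count} complete the proof of Proposition~\ref{prop: step}.

\section{Fibres of small volume}\label{sect: small}

In this section we iterate Proposition~\ref{prop: step} in two ways. The first produces the fibration along which we will argue by induction.

\begin{propos}\label{prop: fibration}
There are a positive integer $\tau$ and a subfield $E$ with $d=d(E)\geqslant1$ such that:
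\begin{enumerate}
\item $E$ is algebraically closed in $K$ and is preserved by all semilinear automorphisms of $X$;
\item both $E$ and $K$ have cost at most $\tau$;
\item $N_E(\mu\tau)\leqslant\bigl(2^{34}\mu\log_22n\bigr)^d$ for all integers $\mu\geqslant1$.
\end{enumerate}
\end{propos}

\begin{proof}
We construct a chain of subfields satisfying (1), starting from $E_0=\kappa$. Write $d_i=d(E_i)$. If $d_i\geqslant1$, define $\theta_i>0$ by
$$\vol(E_i)\theta_i^{d_i}=2^{29d_i},$$
and choose a rational $t\in[\theta_i,2\theta_i]$. Let $E_{i+1}$ be given by Proposition~\ref{prop: step} for the trivial group, this $t$, and a large $\ell$. The bound on the cost of $E_{i+1}$ does not depend on $\ell$, and $K$ has finite cost. So for large $\ell$, Proposition~\ref{prop: Hilbert}(2) gives
$$\vol(E_{i+1})(\ell/2)^{d_{i+1}}\leqslant N_{E_{i+1}}(\ell)\leqslant128^{d_i}(18\ell/t)^{d_{i+1}}.$$
Consequently,
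$$\vol(E_{i+1})\theta_i^{d_{i+1}}\leqslant2^{14d_i}.$$
In particular, $E_{i+1}\neq E_i$. Hence $d_{i+1}<d_i$, and the chain ends at $K$. The same inequality shows that $\theta_{i+1}\geqslant2\theta_i$ whenever $d_{i+1}\geqslant d_i/2$.

The sequence $(\theta_i)$ therefore splits into at most $\log_22n$ segments, in each of which every term is at least twice the preceding one. Thus
\begin{equation}\label{eq: log}
\sum\theta_i\leqslant2\log_2(2n)\max\theta_i.
\end{equation}
All fields in the chain have cost at most $4\sum\theta_i$. This number is at least $\frac12$ by Corollary~\ref{cor: volume}, so its ceiling $\tau$ is at most $8\sum\theta_i$. Let $E$ be a field $E_i$ with the largest $\theta_i$. Then $\vol(E)\tau^d\leqslant(2^{33}\log_22n)^d$, and (3) follows from Proposition~\ref{prop: Hilbert}(1).
\end{proof}

Fix $E$, $d$ and $\tau$ as in Proposition~\ref{prop: fibration}. Let $H\subset\Aut(X)$ be a finite abelian group acting trivially on $E$. For an integer $\mu\geqslant1$ put
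$$W_H(\mu)=\{\chi\mid R_{\mu\tau,\chi}\neq0\},\qquad s_H(\mu)=\log|W_H(\mu)|.$$
These sets are nonempty by Corollary~\ref{cor: volume}. Since $R$ is a domain, writing characters additively we have
\begin{equation}\label{eq: sumset}
W_H(\mu)+W_H(\mu')\subset W_H(\mu+\mu').
\end{equation}
In particular, $s_H$ is nondecreasing. Eigenvectors with different characters are linearly independent over $K^H$, so
\begin{equation}\label{eq: characters}
|W_H(\mu)|\leqslant N_{E'}(\mu\tau)\quad\text{for every subfield $E'\subset K^H$}.
\end{equation}

The second iteration shows that a group with few characters in a low degree still has few characters in a much higher one.

\begin{propos}\label{prop: growth}
For every integer $\mu\geqslant2^{28}$ we have
$$s_H(\mu^8)\leqslant s_H(\mu^2)+8d\log\mu\qquad\text{and}\qquad s_H(\mu^8)\leqslant17s_H(\mu^2)+\frac{112\,d\log\mu}{\mu}.$$
\end{propos}

\begin{proof}
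Put $s=s_H(\mu^2)$, and let $j$ be the largest integer with $7\cdot2^j\leqslant\mu$. Start from $E_0=E$. For $0\leqslant i\leqslant j$, let $E_{i+1}$ be obtained from $E_i$ by Proposition~\ref{prop: step} for the group $H$, with $t_i=2^i\mu\tau$ and $\ell_i=7t_i$. Write $d_i=d(E_i)$.

The cost of $E_{i+1}$ is at most $\tau+4t_i$, and at most $\exp(s)$ characters occur in $R_{\ell_i}$. Propositions~\ref{prop: Hilbert}(2) and~\ref{prop: step}(2) give
\begin{equation}\label{eq: growth}
\vol(E_{i+1})t_i^{d_{i+1}}\leqslant N_{E_{i+1}}(\ell_i)\leqslant2^{14d_i}\exp(s).
\end{equation}
By Corollary~\ref{cor: volume}, the left side is at least $\mu^{d_{i+1}}$. Hence $d_{i+1}\leqslant s/\log\mu+d_i/2$. Since $2^{-j}<14/\mu$, we obtain
$$d_j\leqslant\min\Bigl\{d,\ \frac{2s}{\log\mu}+\frac{14d}{\mu}\Bigr\}.$$
Now \eqref{eq: characters}, Proposition~\ref{prop: Hilbert}(1) and \eqref{eq: growth} give
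$$|W_H(\mu^8)|\leqslant\vol(E_{j+1})(2\mu^8\tau)^{d_{j+1}}\leqslant2^{14d_j}(2\mu^7)^{d_{j+1}}\exp(s)\leqslant\mu^{8d_j}\exp(s).$$
Both inequalities follow.
\end{proof}

\section{Abelian groups}\label{sect: abelian}

In this section we bring in the Galois action and prove Theorem~\ref{theo: main}. We use the following statement, which is proved in Appendix~\ref{sect: appendix}.

\begin{theorem}\label{theo: doubling}
There is an effective absolute constant $C_0$ with the following property. Let $\Gamma$ be a finite abelian group, and let $P\subset\Gamma$ be a nonempty subset with $cP=P$ for every integer $c$ prime to $|\Gamma|$. Suppose that $|P+P|\leqslant\exp(D)|P|$. Then there is a subgroup $\Lambda\subset\Gamma$ such that $|\Lambda|\leqslant\exp(C_0D)|P|$ and $P$ meets at most $\exp(C_0D)$ cosets of $\Lambda$.
\end{theorem}

Let $k$ and $M$ be as in Theorem~\ref{theo: main}, and let $X$ be a Fano variety of dimension $n$ over $k$. Apply Section~\ref{sect: small} to $X_{\overline k}$, and keep the notation $E$, $d$, $\tau$, $W_H$ and $s_H$. All groups below consist of automorphisms defined over $k$.

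\begin{lemma}\label{lemma: Galois}
Let $H\subset\Aut(X)$ be a finite abelian group acting trivially on $E$. If $\chi,\chi'\in W_H(\mu)$ and $r\in\ZZ$, then $r(\chi-\chi')\in W_H(6M\mu)$.
\end{lemma}

\begin{proof}
Put $e=2M|H|$, and let $U\subset(\ZZ/e)^\times$ consist of the units congruent to $1$ modulo $M$. The image of $\Gal(\overline k/k)$ in $(\ZZ/e)^\times$ contains $U$. The representation $R_{\mu\tau}$ is defined over $k$, so $W_H(\mu)$ is stable under $U$.

We claim that if $w\geqslant2$ and $w\equiv r\pmod{2M}$, then $r$ is a sum of $w$ elements of $U$. Subtracting $w-2$ ones, we may assume that $w=2$. By the Chinese remainder theorem we may work at one prime $p$ at a time. If $p$ divides $2M$, write $r=1+(r-1)$. Otherwise $p$ is odd, and every residue modulo a power of $p$ is a sum of two units.

Now choose $w\equiv r\pmod{2M}$ with $2\leqslant w\leqslant2M+1$. Then $r\chi$ is a sum of $w$ elements of $W_H(\mu)$, and $-r\chi'$ is a sum of $6M-w$ such elements. It remains to apply \eqref{eq: sumset}.
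\end{proof}

\begin{propos}\label{prop: kernel}
Let $G\subset\Aut(X)$ be a finite abelian group acting trivially on $E$. Then $|G|\leqslant(CM^4\log2n)^d$, where $C$ is an effective absolute constant.
\end{propos}

\begin{proof}
Let $a_0$ be the least integer with $a_0\geqslant\max\{28,34C_0\}$ and $2^{a_0}\geqslant6M$. Put $a_j=2^ja_0$ and $\mu_j=2^{a_j}$, so that $\mu_{j+1}=\mu_j^2$. We construct a chain of subgroups $G=G_0\supset G_1\supset\cdots$. Given $G_j$, put
$$s_j=s_{G_j}(\mu_j^4),\qquad D_j=\frac{s_{G_j}(\mu_j^4)-s_{G_j}(\mu_j^2)}{a_j}.$$
Then $D_j\leqslant s_j/(34C_0)$. Also $D_j\leqslant6d$ by the first inequality of Proposition~\ref{prop: growth}.

Consider the set
$$P=\{r(\chi-\chi')\mid r\in\ZZ,\ \chi,\chi'\in W_{G_j}(\mu_j^2)\}.$$
It contains $0$ and a translate of $W_{G_j}(\mu_j^2)$, and it lies in $W_{G_j}(6M\mu_j^2)$ by Lemma~\ref{lemma: Galois}. Let $P_i$ be the sum of $2^i$ copies of $P$. By \eqref{eq: sumset} we have $|P_{a_j}|\leqslant\exp(s_j)$. So there is $i<a_j$ with $|P_i+P_i|\leqslant\exp(D_j)|P_i|$.

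Apply Theorem~\ref{theo: doubling} to $P_i$ in the character group of $G_j$. Let $G_{j+1}$ be the annihilator of the resulting subgroup $\Lambda$. Its index is $|\Lambda|$, and its characters are the cosets of $\Lambda$. Therefore
\begin{equation}\label{eq: index}
\log[G_j:G_{j+1}]\leqslant s_j+C_0D_j,\qquad s_{G_{j+1}}(\mu_j^2)\leqslant C_0D_j.
\end{equation}
Put $\varepsilon_j=112\log(\mu_j)/\mu_j$, and note that $\sum\varepsilon_j<1$. The second inequality of Proposition~\ref{prop: growth} gives
$$s_{j+1}=s_{G_{j+1}}(\mu_j^8)\leqslant17C_0D_j+\varepsilon_jd.$$
Using the two bounds on $D_j$, we get $s_1\leqslant(102C_0+1)d$ and $s_{j+1}\leqslant s_j/2+\varepsilon_jd$. Hence
$$\sum_{j\geqslant1}s_j\leqslant(204C_0+4)d.$$

Each $s_j$ is the logarithm of a positive integer, so $s_j=0$ for large $j$. Then $G_j$ acts by scalars on $R_{\mu_j^4\tau}$. For large $j$ this linear system defines a birational map, so $G_j$ is trivial. Summing the first inequalities in \eqref{eq: index}, we obtain
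$$\log|G|\leqslant s_0+6C_0d+2\sum_{j\geqslant1}s_j\leqslant s_0+(414C_0+8)d.$$
Finally, $\exp(s_0)\leqslant(2^{34}\mu_0^4\log_22n)^d$ by \eqref{eq: characters} and Proposition~\ref{prop: fibration}(3), and $\mu_0/M$ is bounded by an absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo: main}]
We use the constant $C$ of Proposition~\ref{prop: kernel} and argue by induction on $n$, for all fields $k$ with the given $M$ at once. In dimension $0$ the group is trivial.

Regularize the action, take an equivariant resolution, and run the equivariant minimal model program over $k$; see \cite{BCHM,Pr}. We may then assume that $X\to B$ is a terminal $G$-Mori fibre space.

Suppose that $\dim B>0$. The base is geometrically rationally connected, so the induction hypothesis applies to the image of $G$ in $\Bir(B)$. The kernel acts faithfully on the generic fibre, which is geometrically rationally connected by \cite{Zh}. The field $k$ is algebraically closed in $k(B)$, so $k(B)$ satisfies the assumption with the same $M$. Thus the induction hypothesis applies to the kernel too. Multiplying the two bounds gives the result.

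Suppose now that $X$ is a Fano variety, and take $E$ from Proposition~\ref{prop: fibration}. It is preserved by $\Gal(\overline k/k)$ and by $G$. So it descends to the function field of a variety $B$ over $k$ of dimension $n-d<n$, and there is a dominant $G$-equivariant rational map $X\dashrightarrow B$. Again $B$ is geometrically rationally connected. By induction, the image of $G$ in $\Bir(B)$ has order at most $(CM^4\log2n)^{n-d}$. The kernel has order at most $(CM^4\log2n)^d$ by Proposition~\ref{prop: kernel}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: main}]
A section $H/H_0$ of $G$ acts faithfully on a model of $k(X)^{H_0}$, which is geometrically rationally connected of dimension $n$. So Theorem~\ref{theo: main} bounds the orders of all abelian sections of $G$. This gives (1).

By a theorem of Sabatini \cite{Sa}, a finite group $G$ of order at least $3$ has an abelian section of order at least $|G|^{c/\log\log|G|}$, where $c>0$ is absolute. Hence
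$$\frac{c\log|G|}{\log\log|G|}\leqslant n\log(CM^4\log2n),$$
which implies (2).
\end{proof}

\begin{rem}
The factor $\log2n$ enters the proof only through \eqref{eq: log}. A version of Proposition~\ref{prop: fibration} with an absolute constant in its place would give a purely exponential bound in Theorem~\ref{theo: main}.
\end{rem}

\appendix
\section{Sets with small doubling}\label{sect: appendix}

Here we prove Theorem~\ref{theo: doubling}. Without the invariance assumption it holds with a constant that depends on the exponent $e$ of $\Gamma$, see \cite{GGMT2}. We need the constant to be absolute. We follow the scheme of \cite{GGMT1}, and replace its final step by an argument with a random matrix over $\ZZ/e$.

Let $\HH$ denote Shannon entropy. For independent random elements $X,Y$ of a finite abelian group, or for their laws, the Ruzsa distance is
$$\rho(X,Y)=\HH(X-Y)-\tfrac12\HH(X)-\tfrac12\HH(Y).$$
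We use the following facts; see \cite{GGMT1,GMT}.
\begin{enumerate}
\item[(E1)] The distance is symmetric, satisfies the triangle inequality, and $|\HH(X)-\HH(Y)|\leqslant2\rho(X,Y)$.
\item[(E2)] For independent $X,Y,Z$ one has $\HH(X+Y+Z)-\HH(X+Y)\leqslant\HH(Y+Z)-\HH(Y)$.
\item[(E3)] For a homomorphism $\pi$ one has $\rho(\pi X,\pi Y)+\rho(X|\pi X,\,Y|\pi Y)\leqslant\rho(X,Y)$. The second term is the average distance between the conditional laws.
\item[(E4)] If $\rho(X,X)=0$, then $X$ is uniform on a coset of a subgroup.
\end{enumerate}

An \emph{ensemble} is a random law on $\Gamma$ that takes finitely many values. To sample it, we draw a law and then draw an element according to that law. All entropies are conditioned on the laws drawn. Independent samples use independently drawn laws. Conditioning on a further random variable gives a new ensemble. Averaging shows that (E1)--(E3) hold for ensembles.

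An ensemble is \emph{symmetric} if its distribution is invariant under multiplication by every unit of $\ZZ/e$. For a symmetric ensemble $X$ put
$$D(X)=\rho(X,X)=\HH(X_1+X_2)-\HH(X),$$
where $X_1,X_2,\dots$ denote independent samples. By (E2),
\begin{equation}\label{eq: linear}
\HH(X_1+\dots+X_j)\leqslant\HH(X)+(j-1)D(X).
\end{equation}

\begin{lemma}\label{lemma: dependent}
Let $Z_1,Z_2,Z_3$ have an arbitrary joint distribution, and let $X_1,X_2,X_3$ be independent of them. Then
$$\HH(Z_1+Z_2+Z_3)\leqslant\HH(X)+2D(X)+\sum_{i=1}^3\bigl(\HH(Z_i+X_i)-\HH(X)\bigr).$$
\end{lemma}

\begin{proof}
Put $Z=\sum Z_i$ and $Y=(Z_i+X_i)_i$. The mutual information of $Z$ and $Y$ is at most that of $(Z_i)_i$ and $Y$. The latter equals $\HH(Y)-3\HH(X)$, so it is bounded by the sum in the statement. Moreover, $\HH(Z|Y)=\HH(X_1+X_2+X_3|Y)\leqslant\HH(X)+2D(X)$.
\end{proof}

\begin{lemma}\label{lemma: decrement}
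There is an effective absolute constant $C_1$ such that for every symmetric ensemble $X$ there is a symmetric ensemble $X'$ with
$$D(X')\leqslant(1-2^{-12})D(X),\qquad\rho(X,X')\leqslant C_1D(X).$$
\end{lemma}

\begin{proof}
Write $h=\HH(X)$, $D=D(X)$ and $\varepsilon=2^{-12}$. Let $S_j$ be the sum of $2^j$ independent samples of $X$. Let $T_j$ be $S_j$ conditioned on $S_j+S_j'$, where $S_j'$ is an independent copy. These ensembles are symmetric. Applying (E3) to the addition map $\Gamma^2\to\Gamma$, we get
$$D(S_{j+1})+D(T_j)\leqslant2D(S_j).$$
For $j<12$, inequality \eqref{eq: linear} gives
$$\HH(T_j+X)\leqslant h+2^{12}D,\qquad\HH(T_j)=2\HH(S_j)-\HH(S_{j+1})\geqslant h-2^{12}D.$$
So $\rho(X,T_j)\leqslant2^{13}D$. If $D(T_j)\leqslant(1-\varepsilon)D$ for some $j<12$, we take $X'=T_j$. Otherwise induction gives $D(S_j)\leqslant(1-\varepsilon+2^j\varepsilon)D\leqslant2D$ for $j<12$, and hence
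\begin{equation}\label{eq: slow}
\HH(S_{12})\leqslant h+24D.
\end{equation}
Assume this from now on.

Put $N=2^{12}-1$. Choose a uniformly random matrix in $\GL_N(\ZZ/e)$, and condition all entropies on it. Let $(Y_1,\dots,Y_N)$ be the image of $(X_1,\dots,X_N)$ under this matrix, and put $h_i=\HH(Y_i|Y_1,\dots,Y_{i-1})$. The mean of the $h_i$ is $h$. The distribution of the matrix is invariant under row operations, so $h_1\geqslant\dots\geqslant h_N$.

By the Chinese remainder theorem, every element of $\ZZ/e$ is a sum of at most three units. So each $Y_i$ is a sum $Z_1+Z_2+Z_3$ of linear forms in $X_1,\dots,X_N$ whose coefficients are units or zero. By symmetry, adding an independent sample of $X$ to such a form gives entropy at most $\HH(S_{12})$. Lemma~\ref{lemma: dependent} and \eqref{eq: slow} now give $h_1\leqslant h+74D$. Consequently $h_N\geqslant h-74ND$. Since
$$h_1-h=\frac1N\sum_{i=1}^{N-1}(N-i)(h_i-h_{i+1}),$$
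there is an index $i$ with
$$\eta:=h_i-h_{i+1}\leqslant\frac{148D}{N-1}\leqslant\frac D{18}.$$

Condition also on $Y_1,\dots,Y_{i-1}$, and put $U=Y_i$ and $V=Y_{i+1}$. Invariance under row operations gives $\HH(U)=\HH(V+cU)=h_i$ for all $c\in\ZZ/e$, while $\HH(V|U)=h_i-\eta$. Let $V_1,V_2$ be conditionally independent copies of $V$ given $U$, and let $c$ be a unit. Each of the pairs
$$(V_1,V_2)\qquad\text{and}\qquad(V_1+cU,\ V_2+U)$$
determines $V_1-cV_2$, and together they determine $(U,V_1,V_2)$. By submodularity,
$$\HH(V_1-cV_2)\leqslant4h_i-\HH(U,V_1,V_2)=h_i+2\eta.$$
Let $X''$ be the ensemble $V|U$, whose entropy is $h_i-\eta$. It follows that the average of $\rho(\zeta,c\zeta)$ over the laws $\zeta$ of $X''$ is at most $3\eta$.

By Lemma~\ref{lemma: dependent} and \eqref{eq: linear}, we have $\HH(X''+X)\leqslant h+(3N+5)D$. Also $\HH(X'')\geqslant h_N$. So $\rho(X'',X)\leqslant C_2D$ for an effective absolute constant $C_2$. By Markov's inequality, there is a law $\zeta$ of $X''$ such that $\rho(\zeta,X)\leqslant3C_2D$ and the average of $\rho(\zeta,c\zeta)$ over the units $c$ is at most $9\eta$.

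Let $X'$ be the ensemble $c\zeta$ with $c$ a uniformly random unit. It is symmetric, and $D(X')\leqslant9\eta\leqslant D/2$. Since $X$ is symmetric, $\rho(X',X)=\rho(\zeta,X)\leqslant3C_2D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo: doubling}]
The uniform law $U_P$ on $P$ is a symmetric ensemble with $D(U_P)\leqslant D$. Iterating Lemma~\ref{lemma: decrement}, we get ensembles $X^{(j)}$ with $D(X^{(j)})\to0$ and $\rho(X^{(j)},U_P)\leqslant2^{12}C_1D$.

Put $\delta=3\cdot2^{12}C_1D$. By Markov's inequality, each $X^{(j)}$ has a law $\zeta_j$ with $\rho(\zeta_j,U_P)\leqslant\delta$ and $\rho(\zeta_j,X^{(j)})\leqslant3D(X^{(j)})$. By (E1), $\rho(\zeta_j,\zeta_j)\to0$. Passing to a convergent subsequence and using (E4), we find a subgroup $\Lambda$ with $\rho(U_\Lambda,U_P)\leqslant\delta$.

By (E1), $\bigl|\log|\Lambda|-\log|P|\bigr|\leqslant2\delta$, which bounds $|\Lambda|$. Let $\pi\colon\Gamma\to\Gamma/\Lambda$ be the projection. Then
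$$\HH(\pi U_P)=\rho(U_\Lambda,U_P)+\tfrac12\bigl(\log|P|-\log|\Lambda|\bigr)\leqslant2\delta.$$
So some coset of $\Lambda$ contains at least $\exp(-2\delta)|P|$ elements of $P$. Adding these elements to representatives in $P$ of the cosets in $\pi(P)$, we get
$$|\pi(P)|\exp(-2\delta)|P|\leqslant|P+P|.$$
Hence $|\pi(P)|\leqslant\exp(2\delta+D)$, as required.
\end{proof}

\end{document}
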